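\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\va}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\om}{\Omega}
\newcommand{\Sg}{\Sigma}
\newcommand{\cE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

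\title[Blow-up sets of the semilinear heat equation]{Rectifiability and Size of Blow-up Sets of the Semilinear Heat Equation via Tangent Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the blow-up set of $\pa_tu-\Delta u=|u|^{p-1}u$ for every $p>1$, with no assumption on the sign of the solution or on its blow-up rate. For the Dirichlet problem in a bounded domain, and for the Cauchy problem with data vanishing at infinity, we prove that this set is $(n-1)$-rectifiable. If $p$ is not one of the finitely many exponents $\frac{j+2}{j-2}$, $3\le j\le n$, then it has locally finite $(n-1)$-dimensional Minkowski content, for all bounded nonconstant data. This extends a theorem of Vel\'azquez from subcritical to supercritical exponents, type II blow-up included.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
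Let $n\ge1$ and $p>1$, and let $\om$ be $\R^n$ or a bounded smooth domain in $\R^n$. We consider
\begin{equation}\label{eq}
\pa_tu-\Delta u=|u|^{p-1}u\ \text{ in }\om\times(-T,0),\qquad u|_{\pa\om}=0,\qquad u(\cdot,-T)=u_0\in L^\infty(\om).
\end{equation}
Here $u$ is the classical solution, bounded on $\om\times(-T,t)$ for every $t<0$, and $t=0$ is its first blow-up time. Put
\[
\tau=-t,\qquad\beta=\frac1{p-1},\qquad\kappa=\beta^\beta,\qquad d=\frac{2(p+1)}{p-1},\qquad m=\lceil d\rceil\ge3 .
\]
The functions $\pm\kappa\tau^{-\beta}$ solve the equation. The exponent $p$ is Sobolev subcritical, critical or supercritical according as $n<d$, $n=d$ or $n>d$. The blow-up is of type I if $\tau^\beta u$ is bounded, and of type II otherwise.

\begin{defn}[Blow-up points and ODE points]
The blow-up set $\Sg$ consists of those $x\in\om$ for which $u$ is unbounded in every neighborhood of $(x,0)$. We call $x\in\Sg$ an ODE point if $\tau^\beta u(x+\sqrt\tau y,t)$ tends to $\kappa$ or to $-\kappa$ as $t\to0$, locally uniformly in $y$. The set of all other blow-up points is denoted by $\Sg_*$.
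\end{defn}

A basic question is how large $\Sg$ can be. It can be a hypersurface \cite{GK89}, and one expects nothing larger unless $u$ is independent of $x$.

\subsection{Previous results on blow-up sets}
For subcritical $p$, blow-up in $\R^n$ or in a convex domain is of type I, and every blow-up point is an ODE point \cite{GK85,GK87,GK89,GMS04}. In this range Vel\'azquez \cite{Vel93} proved that $\HH^{n-1}(\Sg)$ is locally finite for nonnegative solutions of the Cauchy problem with nonconstant data. Finer information comes from the Liouville theorems of Merle and Zaag \cite{MZ98,MZ00}; see for instance \cite{Zaa02}.

For $n\ge d$, new phenomena appear. There are nonconstant self-similar profiles \cite{Lep88,BQ89} and type II solutions \cite{HV94,Sch12,Har20}, including the collapsing tubes recently constructed in \cite{DMWZ26}. Partial regularity and defect measures were studied in \cite{CDZ07,WW21}. The result closest to ours is due to K.~Wang, Wei and Wu \cite{WWW25}. For positive type I solutions with supercritical $p$, they showed that $\Sg$ is the union of an $(n-1)$-rectifiable set and a set of dimension at most $n-3$. Their proof uses an energy gap between $\kappa$ and the other bounded positive profiles. For general solutions with $n\ge d$, we know of no earlier proof even that $\Sg$ has Lebesgue measure zero.

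Our method comes from a different equation. Fu, W.~Wang, Wu and Zhang \cite{FWWZ26} proved rectifiability and Minkowski bounds for every time slice of the singular set of a suitable harmonic map flow. They stratify one slice by the spatial symmetries of tangent measures. They then bound its distance from planes by the drop of a Gaussian density, which allows them to apply the Reifenberg theory of Naber and Valtorta \cite{NV17}. They remark that such a stratification should also be available for \eqref{eq}. As explained below, it cannot by itself bound the size of $\Sg$.

\subsection{Main results, difficulties and strategies}
Our first theorem holds for all exponents.

\begin{thm}\label{main1}
Let $p>1$, let $u$ solve \eqref{eq}, and let $K\subset\om$ be compact.
\begin{enumerate}[label=$(\arabic*)$]
\item The set $\Sg_*$ is closed in $\om$, and it is empty if $m>n$. If $m\le n$, it is $(n-m)$-rectifiable and $\cL^n(B_r(\Sg_*\cap K))\le Cr^m$ for $r\in(0,1)$.
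\item If $\Sg\ne\om$, then $\Sg$ is $(n-1)$-rectifiable; in particular $\dim_\HH\Sg\le n-1$. If in addition $K\cap\Sg_*=\emptyset$, then
\begin{equation}\label{mink}
\cL^n(B_r(\Sg\cap K))\le Cr\qquad\text{for }r\in(0,1).
\end{equation}
\item We have $\Sg\ne\om$ if $\om$ is bounded, or if $\om=\R^n$ and $u_0(x)\to0$ as $|x|\to\infty$.
\end{enumerate}
The constants depend on $u$ and $K$.
\end{thm}

The second theorem carries \eqref{mink} across $\Sg_*$ and removes the decay assumption.

\begin{thm}\label{main2}
Let $u$ solve \eqref{eq}, with $u_0$ nonconstant if $\om=\R^n$. Assume that
\begin{equation}\label{NB}
p\notin\Big\{\frac{j+2}{j-2}:j\in\mathbb Z\cap[3,n]\Big\},\quad\text{or the blow-up is of type I}.
\end{equation}
Then $\Sg$ is $(n-1)$-rectifiable and \eqref{mink} holds for every compact $K\subset\om$. In particular, $\HH^{n-1}(\Sg\cap K)<\infty$.
\end{thm}

\begin{rem}
The dimension $n-1$ is optimal. So is $n-m$ when $d<n$ is not an integer. In that case $p$ lies between the Sobolev and Joseph--Lundgren exponents of $\R^m$, so there is a bounded nonconstant self-similar profile on $\R^m$ \cite{Lep88,BQ89}, and we may add $n-m$ idle variables.
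\end{rem}

\begin{rem}
For type II blow-up at the exponents listed in \eqref{NB}, two questions remain open. We do not prove that $\HH^{n-1}(\Sg)$ is finite near $\Sg_*$, and we do not exclude $\Sg=\R^n$ for data without decay. The only obstruction in our proof is concentration of energy on the background $\pm\kappa\tau^{-\beta}$. This does occur for $n=6$ and $p=2$ \cite{Har20}.
\end{rem}

\subsubsection{Challenges for this equation}\

\emph{1. The largest part of $\Sg$ lies in no proper stratum.} At an ODE point the tangent measure is invariant under all spatial translations. Hence no estimate on the strata restricts these points.

\emph{2. Rescalings are not bounded.} Their limits may be singular, change sign, or carry a defect measure. The energy gap of \cite{WWW25} does not cover such limits, so it is not clear that the ODE points form an open subset of $\Sg$.

\emph{3. The order of vanishing may degenerate.} The measure of $\Sg$ near an ODE point depends on how fast $\tau^\beta u$ approaches $\pm\kappa$. This rate must be controlled uniformly as the point tends to $\Sg_*$.

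\subsubsection{Strategies to overcome the difficulties}
We run the time-slice argument of \cite{FWWZ26} twice. With the Giga--Kohn energy, it controls the points where $u$ is far from every solution of the ODE. At the other blow-up points we use instead Poon's frequency \cite{Poo96} of $\tau^\beta u\mp\kappa$, whose tangent objects are nonconstant caloric polynomials. For elliptic problems, frequency and Reifenberg theory were combined in \cite{DMSV18}.

For the second difficulty, we prove a Liouville theorem for ancient solutions with small gradient, valid for all $p$, along the lines of \cite{MZ98,MZ00}. For the third, we show that unbounded vanishing order produces a self-similar limit that blows up everywhere. Dimension reduction and an argument of Kato \cite{Kat59} identify its profile as $\pm\kappa$. Marstrand's theorem then removes the defect measure, as in the elliptic work \cite{WW15}.

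Section \ref{sPre} collects monotonicity and compactness results. Section \ref{sStrat} introduces the scale on which $u$ behaves like an ODE solution, and Section \ref{sFreq} treats the frequency. Section \ref{sCover} states the covering lemma and its two applications. After recalling the Reifenberg-type theorems in Section \ref{sReif}, we verify the hypotheses of that lemma in Sections \ref{sL2} and \ref{sDich}, and prove it in Section \ref{sProofCover}. Section \ref{sMain} contains the proofs of the main theorems.

\subsection{Notations and conventions}
\begin{itemize}
\item Constants $C,c>0$ may change between lines. We pass to subsequences without relabeling.
\item $B_r(A)$ is the $r$-neighborhood of $A$, and $Q_r(x,t)=B_r(x)\times(t-r^2,t)$.
\item A set is $k$-rectifiable if countably many Lipschitz images of $\R^k$ cover it up to an $\HH^k$-null set.
\item $\ud\gamma=\rho\ud y$ with $\rho=(4\pi)^{-n/2}e^{-|y|^2/4}$. We write $\|\cdot\|_q$ for the norm of $L^q(\gamma)$, and $\|\cdot\|=\|\cdot\|_2$. The operator $L=\Delta-\frac12y\cdot\na$ acts as $-\frac j2$ on Hermite polynomials of degree $j$.
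\item $s_r=-2\log r$, \ $u_{x,r}(z,t)=r^{2\beta}u(x+rz,r^2t)$, \ and $\cZ_xu(z,t)=2\beta u+(z-x)\cdot\na u+2t\pa_tu$.
\end{itemize}

\section{Preliminaries}\label{Preliminaries}\label{sPre}

The results of this section are variants of those in \cite{GK85,GK87,CDZ07,WW21}. Fix a compact set $K\subset\om$. If $\om$ is bounded, choose a compact neighborhood $K'\subset\om$ of $K$, and $\chi\in C_0^\infty(\om,[0,1])$ equal to $1$ near $K'$. If $\om=\R^n$, take $K'=\R^n$ and $\chi\equiv1$; in this case we also allow $K=\R^n$.

\subsection{A global energy estimate}

\begin{lem}\label{poly}
If $\om$ is bounded, then $\int_{-T/2}^t\int_\om(|\na u|^2+|u|^{p+1})\le C\tau^{-2\beta}$.
\end{lem}

\begin{proof}
The energy $\int_\om(\frac12|\na u|^2-\frac1{p+1}|u|^{p+1})$ is nonincreasing. Hence for $t\ge-T/2$ the function $a=\frac12\int_\om u^2$ satisfies
\[
a'\ge-C+\frac2d\int_\om|u|^{p+1}\ge-C+ca^{\frac{p+1}2}.
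\]
Since $a$ is finite for $t<0$, ODE comparison gives $a\le C\tau^{-2\beta}$. Integrating the first inequality bounds the term $|u|^{p+1}$. The energy bound then controls the gradient.
\end{proof}

\subsection{Monotonicity formula}
For $X=(x,t_0)$ with $x\in K'$ and $t_0\le0$, let
\[
w(y,s)=w_X(y,s)=e^{-\beta s}u(x+e^{-s/2}y,t_0-e^{-s}),\qquad\zeta(y,s)=\chi(x+e^{-s/2}y).
\]
Then
\begin{equation}\label{weq}
w_s=Lw-\beta w+|w|^{p-1}w,
\end{equation}
and $w_s=-\frac12\tau^\beta\cZ_xu$ when $t_0=0$. Set
\[
e(w)=\frac{|\na w|^2}2+\frac{\beta w^2}2-\frac{|w|^{p+1}}{p+1},\qquad E(s)=\int e(w)\zeta^2\ud\gamma,\qquad I(s)=\frac12\int w^2\zeta^2\ud\gamma .
\]

\begin{prop}[Monotonicity formula]\label{mono}
There are $r_0,\Lambda>0$ and a continuous function $\Theta(X,r)\in[0,\Lambda]$, defined for $X\in K'\times[-r_0^2,0]$ and $0<r\le r_0$, such that $|\Theta(X,r)-E(s_r)|\le r$. Moreover, for $r\le R\le r_0$ and $s\ge s_r$,
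\begin{gather}
\Theta(X,R)-\Theta(X,r)\ge\frac12\int_{s_R}^{s_r}\!\!\int w_s^2\zeta^2\ud\gamma\ud s,\label{drop}\\
\big(2(I(s)-r)_+\big)^{\frac{p+1}2}\le d\,\Theta(X,r),\label{crit0}\\
\int_s^{s+1}\!\!\int(|\na w|^2+|w|^{p+1})\zeta^2\ud\gamma\ud s'\le C(\Theta(X,r)+r)^{\frac2{p+1}}.\label{morrey}
\end{gather}
\end{prop}

\begin{proof}
Testing \eqref{weq} with $w_s\zeta^2$ and with $w\zeta^2$ gives
\begin{equation}\label{EI}
E'\le-\frac12\int w_s^2\zeta^2\ud\gamma+b,\qquad\Big|I'+2E-\frac2d\int|w|^{p+1}\zeta^2\ud\gamma\Big|\le b,
\end{equation}
where $b(s)=C\int(1+|y|)(1+|\na w|^2+|w|^{p+1})|\na\chi|(x+e^{-s/2}y)\ud\gamma$. This integrand is supported in $\{|y|\ge ce^{s/2}\}$. By Lemma \ref{poly}, $\int_{s_r}^\infty b\le r$ for $r\le r_0$ if $r_0$ is small. Put $\Theta(X,r)=E(s_r)+\int_{s_r}^\infty b$. Then \eqref{drop} holds, and $\Theta(X,r)\le\Theta(X,r_0)\le\Lambda$.

For $s\ge s_r$ we have $E(s)\le\Theta(X,r)$. By Jensen's inequality, $\tilde I=I+\int_{s_r}^sb$ satisfies
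\[
\tilde I'\ge-2\Theta(X,r)+\frac2d\big(2(\tilde I-r)_+\big)^{\frac{p+1}2}.
\]
If the right side were ever positive, $\tilde I$ would become infinite at a finite $s$. This proves \eqref{crit0} and $\Theta\ge0$. Integrating the second inequality in \eqref{EI} now bounds the term $|w|^{p+1}$ in \eqref{morrey}, and $E\le\Theta$ bounds the gradient term.
\end{proof}

\subsection{Partial regularity results}

\begin{lem}\label{epsreg}
There is $\va_0\in(0,r_0)$ with the following property. If $R\le r\le\va_0$ and $\Theta(X,r)\le\va_0$ for all $X\in Q_R(X_0)$, then $|u|\le CR^{-2\beta}$ in $Q_{R/2}(X_0)$.
\end{lem}

\begin{proof}
Let $\ell$ be the parabolic distance to the parabolic boundary of $Q_R(X_0)$. For $t_1<t_0$, maximize $\ell|u|^{1/(2\beta)}$ over $Q_R(X_0)\cap\{t\le t_1\}$. It suffices to show that the maximum is at most $2$. Suppose that it exceeds $2$ and is attained at $X$, and put $\lambda=|u(X)|^{-1/(2\beta)}$. Then $|u|\le(2/\lambda)^{2\beta}$ in $Q_\lambda(X)$. Parabolic estimates give $|u|\ge\frac12\lambda^{-2\beta}$ in $Q_{c\lambda}(X)$. For small $\va_0$ this contradicts \eqref{morrey} at $s=s_{c\lambda}$.
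\end{proof}

\subsection{Compactness and blow-ups}
A \emph{sequence of rescalings} is a sequence $u_j=u_{x_j,r_j}$ with $r_j\to0$ and $\dist(x_j,K)\to0$. We write $\Theta_j$ for $\Theta$ in the coordinates of $u_j$. By \eqref{drop} and \eqref{morrey}, for $t_1<t_2<0$ and large $j$,
\begin{equation}\label{uloc}
\int_{t_1}^{t_2}\!\!\int_{B_1(z)}(|\na u_j|^2+|\pa_tu_j|^2+|u_j|^{p+1})\le C(t_1,t_2)\qquad\text{whenever }x_j+r_jz\in K'.
\end{equation}
Along a subsequence, $u_j\to v$ in $L^2_{\rm loc}\cap L^p_{\rm loc}$ and $|u_j|^{p+1}\ud x\ud t\rightharpoonup^*\mu$ on $\R^n\times(-\infty,0)$. The function $v$ is a distributional solution, and $\mu\ge|v|^{p+1}\ud x\ud t$.

\begin{defn}[Limit pairs]
We call such a $P=(v,\mu)$ a limit pair. Its concentration set $\cS(P)\subset\R^n\times(-\infty,0]$ consists of the points near which $\mu$ does not have a bounded density. Its blow-up set is $\Sg(P)=\{x:(x,0)\in\cS(P)\}$. The pair is \emph{flat} on an open interval $J\subset(-\infty,0)$ if $\cS(P)$ misses $\R^n\times J$ and $v$ is independent of $x$ there. When no interval is named, $J=(-\infty,0)$.
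\end{defn}

The class of limit pairs is invariant under spatial translations and parabolic dilations. It is sequentially compact by a diagonal argument.

Fix $0\le\eta\in C_0^\infty(0,1)$ with integral one. Let $w_X$ and $\mu_X$ denote $v$ and $\mu$ in similarity variables about $X$, normalized so that $|v|^{p+1}\ud x\ud t$ corresponds to $|w_X|^{p+1}\ud y\ud s$. Define
\[
\Phi(X,r)=\frac1d\iint\eta(s-s_r)\rho\ud\mu_X+\frac14\iint\eta'(s-s_r)w_X^2\ud\gamma\ud s .
\]

\begin{lem}\label{pairs}
Let $u_j\to P=(v,\mu)$, and let $X=(x,t_0)$ with $t_0\le0$.
\begin{enumerate}[label=$(\arabic*)$]
\item $\Phi\in[0,\Lambda]$ is nondecreasing in $r$ and continuous in $(P,X,r)$. If $X_j\to X$, then
\begin{equation}\label{sandwich}
\limsup_j\Theta_j(X_j,r/2)\le\Phi(X,r)\le\liminf_j\Theta_j(X_j,r).
\end{equation}
\item $X\notin\cS(P)$ if and only if $\Phi(X,r)<\va_0$ for some $r$. In this case the $u_j$ are uniformly bounded near $X$, and they converge in $C^1$ near $X$ if $t_0<0$. In particular, limits of blow-up points, of rescalings or of limit pairs, are blow-up points of the limit.
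\item If $X\in\cS(P)$ and $t_0<0$, then $\mu(Q_r(X))\ge cr^{n+2-d}$ for all $r>0$.
\item If $\cS(P)$ misses $\R^n\times J$ and $v$ is bounded there, then for every $z\in\R^n$ the function $w=w_{(z,0)}$ satisfies, at the times in $J$,
\begin{equation}\label{crit}
\|w\|^{p+1}\le d\int e(w)\ud\gamma\le\kappa^{p+1}+\frac d2\|\na w\|^2 .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By the second inequality in \eqref{EI}, $\Phi(X,r)$ is the limit of the averages $\int\eta(s-s_r)E(s)\ud s$ computed for $u_j$ at $X_j$. The Gaussian tails are uniformly small by \eqref{uloc} and Lemma \ref{poly}. This gives (1).

If $\Phi(X,r)<\va_0$, then \eqref{sandwich} and Lemma \ref{epsreg} bound $u_j$ near $X$, and parabolic estimates give the convergence. Next, \eqref{morrey} at the centers $(z,t_0)$ yields $\mu_X(B_1(y)\times(s,s+1))\le C$ for all $y$ and $s$. By H\"older's inequality, there is a fixed $R\ge1$ such that
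\[
\Phi(X,r)\le\frac{\va_0}2+C\mu_X\big(B_R\times(s_r,s_r+1)\big)^{\frac2{p+1}}\le\frac{\va_0}2+C\big(r^{d-n-2}\mu(Q_{Rr}(X))\big)^{\frac2{p+1}}.
\]
This proves the converse in (2), and also (3).

For (4), integrate \eqref{crit0}, taken at $s=s_r$, against a nonnegative test function of $s$. Pass to the limit as in (1), using Fatou's lemma on the left. The second inequality in \eqref{crit} holds because $\frac\beta2a^2-\frac1{p+1}|a|^{p+1}\le\frac1d\kappa^{p+1}$ for all $a\in\R$.
\end{proof}

A pair is \emph{self-similar} if it is invariant under parabolic dilations about the origin. In similarity variables it then has the form $(W(y),\mu_0\otimes\mathrm ds)$.

\begin{lem}\label{sym}
Let $u_j\to P$, let $V\subset\R^n$ be a subspace, and let $J$ be $(-1,0)$ or $(-\infty,0)$.
\begin{enumerate}[label=$(\arabic*)$]
\item If $\cZ_0u_j\to0$ and $\pa_\xi u_j\to0$ for all $\xi\in V$ in $L^2_{\rm loc}(\R^n\times J)$, then $P$ is self-similar and $V$-invariant on $J$.
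\item Let $P$ be self-similar and $V$-invariant on $J$, and let $S_0=\{x/\sqrt\tau:(x,t)\in\cS(P),\ t\in J\}$. Then $\mu_0(B_r(y))\ge cr^{n-d}$ for $y\in S_0$ and small $r$, locally uniformly in $y$. Consequently $\HH^{n-1}(S_0)=0$.
\item If moreover $\dim V>n-d$, then $P$ is flat on $J$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The invariance of $v$ is clear. We work in similarity variables. The identity
\begin{equation}\label{wsq}
|\na w_j|^2=|w_j|^{p+1}-\beta w_j^2+\tfrac12(L-\pa_s)w_j^2
\end{equation}
shows that $e(w_j)\to\frac1d\mu_{(0,0)}+\frac14L(W^2)$ in distributions. For $\pa=\pa_s$, or $\pa=\pa_\xi$ with $\xi\in V$,
\[
\pa e(w_j)=\dv(\pa w_j\na w_j)-\pa w_j\big(\pa_sw_j+\tfrac12y\cdot\na w_j\big)\to0 .
\]
Hence $\mu$ is invariant too.

(2) The lower bound is Lemma \ref{pairs}(3). Since $d>2$, a Vitali covering gives $\HH^{n-1}(S_0)=0$.

(3) Invariance gives $\mu_0(B_r(y))\le Cr^{\dim V}$ locally, so $S_0=\emptyset$. Thus $W$ is a classical stationary solution of \eqref{weq} on $V^\perp$, whose dimension is $\ell<d$. Testing the equation with $y\cdot\na W$ and with $(\ell-\frac12|y|^2)W$ gives the identity of Giga and Kohn \cite{GK85},
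\begin{equation}\label{poho}
\int_{V^\perp}\big(d-\ell+\tfrac12|y|^2\big)|\na W|^2e^{-|y|^2/4}\ud y=0 .
\end{equation}
The integrations by parts are justified because $\int_{B_R}(|\na W|^2+|W|^{p+1})$ grows polynomially, by \eqref{uloc}. So $W$ is constant.
\end{proof}

Limits of the dilations of $u$, or of a pair $P$, about a fixed point $(z,0)$ are called \emph{tangent pairs} when the scale tends to $0$. For a pair, they are called \emph{blow-downs} when the scale tends to $\infty$.

\begin{cor}\label{tangent}
Tangent pairs and blow-downs are self-similar. If $u_j$ converges to a self-similar pair, then $\cZ_0u_j\to0$ in $L^2_{\rm loc}$. If $P$ is self-similar and $V$-invariant, then its tangent pairs at $z$ are invariant under $V+\R z$.
\end{cor}

\begin{proof}
For tangent pairs, blow-downs and self-similar pairs, $\Phi((0,0),r)$ is independent of $r$. Then \eqref{sandwich} and \eqref{drop} give $\cZ_0u_j\to0$ for any approximating sequence, and Lemma \ref{sym}(1) applies. For the last claim, pass to coordinates centered at $z$ with scale $\lambda$. The dilation about $0$ by the factor $1+a\lambda$ converges, as $\lambda\to0$, to the translation by $az$.
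\end{proof}

\section{Quantitative spatial stratification}\label{sStrat}

We measure closeness to the ODE by the condition
\begin{equation}\label{G}
\tau^\beta|v|\le2\kappa,\qquad\tau^{\beta+\frac12}|\na v|\le\delta_0,
\end{equation}
where $\delta_0=\delta_0(n,p)\in(0,1)$ is fixed in Proposition \ref{liouville}. A limit pair satisfies \eqref{G} on an open subset of $\{t<0\}$ if it has no concentration there and $v$ obeys these bounds.

\begin{defn}[ODE scale]
For $x\in\om$, let $\varrho(x)$ be the supremum of all $0\le r\le\min\{\sqrt{T/2},\dist(x,\pa\om)\}$ such that $u$ satisfies \eqref{G} in $Q_r(x,0)$. For a limit pair $P$, define $\varrho_P(x)\in[0,\infty]$ in the same way, with no upper bound on $r$.
\end{defn}

These functions are $1$-Lipschitz unless they are identically infinite. Condition \eqref{G} passes to limits, so the ODE scale is upper semicontinuous under convergence to a limit pair. The sets $\{\varrho<r\}$ will serve as quantitative strata.

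\subsection{Estimates near the constant profile}
Let $v$ be a solution and let $w=w_{(0,0)}$. We use two versions of the difference $w-\kappa$.
\begin{itemize}
\item In the \emph{entire case}, \eqref{G} holds on all of $\R^n$ during the times considered. We put $\vp=w-\kappa$ and $\omega=0$.
\item In the \emph{local case}, \eqref{G} holds in $Q_1(0,0)$. We fix $\chi_1\in C_0^\infty(B_1,[0,1])$ equal to $1$ on $B_{1/2}$. For $s>0$ we put $\vp=\chi_1(e^{-s/2}y)(w-\kappa)$ and $\omega(s)=\exp(-c_0e^s)$.
\end{itemize}
In both cases
\begin{equation}\label{phieq}
\vp_s=L\vp+\vp+q(\vp)+g,\qquad q(a)=\frac p{2\kappa}a^2+O(|a|^3),\quad|q'(a)|\le C|a|\quad(|a|\le3\kappa).
\end{equation}
In the entire case $g=0$. In the local case $g$ is bounded and supported in $\{|y|\ge\frac12e^{s/2}\}$, and we choose $c_0$ so small that $\|g(s')\|_4\le C\omega(s)$ for $s'\ge s-3$. Estimates in the local case are always used for $s>3$.

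Nelson's theorem \cite{Nel73} states that $\|e^{sL}f\|_4\le\|f\|$ for $s\ge\log3$. Since $(\pa_s-L)|\vp|\le C|\vp|+|g|$, we obtain
\begin{equation}\label{hyper}
\|\vp(s)\|_4\le C\|\vp(s')\|+C\omega(s)\qquad\text{for }s-3\le s'\le s-2 .
\end{equation}
Following \cite{FK92}, we split $\vp=\vp_++\vp_0+\vp_-$ into its Hermite components of degree at most $1$, equal to $2$, and at least $3$. Let $h=|y|^2-2n$.

\begin{lem}\label{lyap}
There are $\delta_1,\va_1>0$, depending only on $n$ and $p$, with the following property. Put $Y=\|\vp_-\|^2-\|\vp_+\|^2-\va_1\int\vp h\ud\gamma$. If $\|\vp\|\le\delta_1$ on $[a-2,b]$, then
\[
c\int_a^b\|\vp\|^2\ud s\le Y(a)-Y(b)+C\sup_{[a-2,a]}\|\vp\|^3+C\omega(a).
\]
\end{lem}

\begin{proof}
Write $\vp^\perp=\vp_++\vp_-$. By \eqref{phieq},
\begin{align*}
(\|\vp_-\|^2-\|\vp_+\|^2)'&\le-\|\vp^\perp\|^2+C(\|\vp\|_4^3+\omega),\\
\Big(\int\vp h\ud\gamma\Big)'&\ge\frac p{2\kappa}\int\vp^2h\ud\gamma-C(\|\vp\|_4^3+\omega).
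\end{align*}
The Hermite recurrence gives $\int\vp_0^2h\ud\gamma=8\|\vp_0\|^2$. Since $h\ge-2n$ and $\|h\vp_0\|\le C\|\vp_0\|$, it follows that $\int\vp^2h\ud\gamma\ge4\|\vp_0\|^2-C\|\vp^\perp\|^2$. For small $\va_1$ we therefore have
\[
Y'\le-c\|\vp\|^2+C(\|\vp\|_4^3+\omega).
\]
Integrate this, apply \eqref{hyper}, and absorb the cubic term by taking $\delta_1$ small.
\end{proof}

\subsection{A Liouville theorem}

\begin{lem}\label{forward}
A limit pair that is flat on $(t_1,t_2)$ is flat on $(t_1,0)$. On this interval, $v=0$ or $v=\pm\kappa(T'-t)^{-\beta}$ with $T'\ge0$.
\end{lem}

\begin{proof}
By \eqref{crit}, $\tau^\beta|v|\le\kappa$ as long as the pair is flat. This gives the form of $v$. Take $t_2$ maximal and suppose that $t_2<0$. If $r$ is small and $|t_0-t_2|\le r^2/4$, then $\Phi((x,t_0),r)$ involves only times in $(t_1,t_2)$. Hence it is at most $Cr^{4\beta}<\va_0$, for every $x$. By \eqref{sandwich} and Lemma \ref{epsreg}, there is no concentration and $v$ is bounded in a slab around $t=t_2$. Uniqueness of bounded solutions then contradicts the maximality of $t_2$.
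\end{proof}

\begin{prop}\label{liouville}
If $\delta_0=\delta_0(n,p)$ is small, then every limit pair that satisfies \eqref{G} on $\R^n\times(-\infty,t_1)$ for some $t_1\le0$ is flat.
\end{prop}

\begin{proof}
By Lemma \ref{forward}, it suffices to show that $\na w=0$ for $s$ near $-\infty$.

\emph{Step 1. The backward limit.} The energy of $w$ is bounded and monotone. So every limit of time translates of $w$ as $s\to-\infty$ is a stationary solution $W$ with $|W|\le2\kappa$ and $|\na W|\le\delta_0$. We may assume that $\delta_1<\kappa/2$. By compactness, if $\delta_0$ is small, each such $W$ is within $\delta_1/2$ of $\{0,\pm\kappa\}$ in $L^2(\gamma)$. After a dilation and a change of sign, either $\|w\|\le\delta_1$ for all $s\le0$, or $\|w-\kappa\|\le\delta_1$ for all $s\le0$.

In the first case $\|w\|'\le-\beta\|w\|+C\|w\|_4^{\min\{p,2\}}$, and \eqref{hyper} holds for $w$. Thus $M=\sup_{s\le0}\|w\|$ satisfies $M\le CM^{\min\{p,2\}}$. If $\delta_1$ was chosen small, then $M=0$. We now treat the second case, with $\vp=w-\kappa$.

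\emph{Step 2. Exponential decay.} By Lemma \ref{lyap}, $F(s)=\int_{-\infty}^s\|\vp\|^2$ is finite. Put $a(s)^2=F(s)-F(s-4)$. The gradient $U=\na\vp$ solves $U_s=LU+(\frac12+q'(\vp))U$, so \eqref{hyper} holds for $U$ as well. Together with Caccioppoli's inequality, this gives
\[
\|\vp(s)\|_4+\|U(s)\|_4\le Ca(s).
\]
In particular $Y(-\infty)=0$, and Lemma \ref{lyap} yields
\begin{equation}\label{Fbound}
cF(s)\le-Y(s)\le Ca(s)^2+\va_1\int\vp h\ud\gamma .
\end{equation}
Apply \eqref{crit} to $w(\cdot+\xi,s)$ with $|\xi|\le1$. By convexity, its left side is at least $\kappa^{p+1}+(p+1)\kappa^p\int\vp(y+\xi,s)\ud\gamma$. Hence
\begin{equation}\label{kaplan}
\int\vp(y+\xi,s)\ud\gamma(y)\le C\|U(s)\|_4^2\le Ca(s)^2 .
\end{equation}
Sum this over $\xi=\pm e_1,\dots,\pm e_n$. The linear part of $\vp$ cancels, and $\vp_0$ contributes $\frac14\int\vp h\ud\gamma$. With $\bar\vp=\int\vp\ud\gamma$, we get $\int\vp h\ud\gamma\le C(a^2+|\bar\vp|+\|\vp_-\|)$. Duhamel's formula gives
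\[
|\bar\vp(s)|\le Ce^s+C\int_s^0e^{s-s'}a(s')^2\ud s',\qquad\|\vp_-(s)\|\le C\int_{-\infty}^se^{-\frac{s-s'}2}a(s')^2\ud s'.
\]
Inserting these bounds into \eqref{Fbound}, we find
\[
F(s)\le Ce^s+C\int_{-\infty}^0e^{-\frac{|s-s'|}2}F'(s')\ud s'.
\]
Multiply by $\theta(s)=\min\{e^{-\lambda s},R\}$, where $\lambda\le\frac14$ and $R\ge1$, and integrate over $s\le0$. This gives
\[
\int F\theta\le C+C\int F'\theta\le C+C\lambda\int F\theta,
\]
and the middle expression is finite. Fix $\lambda$ small and let $R\to\infty$. Since $F$ is monotone, $F(s)=O(e^{\lambda s})$.

\emph{Step 3. Conclusion.} Suppose that $a=O(e^{bs})$ with $b>0$. Duhamel's formula on each Hermite component gives $\vp=e^{s/2}\ell+O(e^{b's})$ in $L^2(\gamma)$ for every $b'<\min\{2b,1\}$, where $\ell$ is a linear function. After finitely many steps we obtain $a=O(e^{s/2})$ and $\vp=e^{s/2}\ell+O(e^{3s/4})$. Now \eqref{kaplan} forces $\ell(\xi)\le0$ for $|\xi|\le1$. So $\ell=0$ and $a=O(e^{3s/4})$.

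Finally, $\|U\|'\le\frac12\|U\|+Ca(s)\|U(s-2)\|$. The function $M(s)=\sup_{s'\le s}e^{-s'/2}\|U(s')\|$ tends to $0$ at $-\infty$. Integrating, we get $M(s)\le Ce^{3s/4}M(s)$. Hence $U=0$ near $s=-\infty$.
\end{proof}

\subsection{Lower bounds for the ODE scale}

\begin{prop}\label{odereg}
Suppose that a sequence of rescalings $u_j=u_{x_j,r_j}$ converges to a pair that is flat on $(-1,0)$. Then $\varrho(x_j)\ge r_j/2$ for large $j$. Likewise, if limit pairs $P_j$ converge to such a pair, then $\varrho_{P_j}(0)\ge\frac12$ for large $j$.
\end{prop}

\begin{proof}
Call a point bad if $u_j$ violates \eqref{G} there. By Lemmas \ref{pairs}(2) and \ref{forward}, there are $R_j\to\infty$ with $R_jr_j\to0$ such that $B_{4R_j}\times[-\frac12,-R_j^{-1}]$ contains no bad point.

Suppose that $Q_{1/2}(0,0)$ contains a bad point. Starting from it, move from a bad point $(z,t)$ to a bad point $(z',t')$ with $2\tau\le\tau'\le\frac12$ and $|z'-z|\le R_j\sqrt{\tau'}$, for as long as possible. The total displacement is at most $3R_j$. So the last point $(z_j,t_j)$ has $\tau_j<R_j^{-1}$.

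Rescale about $(z_j,0)$ by $\sqrt{\tau_j}$. The limit pair satisfies \eqref{G} for $t<-2$, so it is flat by Proposition \ref{liouville}. Then $\tau^\beta|v|\le\kappa$, $\na v=0$, and the convergence is $C^1$ near $(0,-1)$. This contradicts the badness of $(z_j,t_j)$.

The statement for pairs follows from upper semicontinuity of the ODE scale and a diagonal argument.
\end{proof}

\begin{cor}\label{uniform}
We have $\Sg_*=\{\varrho=0\}$. Moreover, let $v$ be either $u_{x,r}$ with $x\in\Sg\cap K$ and $0<r\le\varrho(x)$, or the first component of a pair $P$ with $0\in\Sg(P)$ and $\varrho_P(0)\ge1$. After replacing $v$ by $-v$ if necessary, its local function $\vp$ satisfies
\begin{equation}\label{decay}
\|\vp(s)\|+\int_s^\infty\|\vp\|^2\to0\qquad\text{as }s\to\infty,
\end{equation}
uniformly over all such $v$.
\end{cor}

\begin{proof}
Take any such $v_j$ and rescale them by any $\lambda_j\to0$. The limit pair satisfies \eqref{G} everywhere and has $0$ as a blow-up point. By Proposition \ref{liouville} and Lemma \ref{forward}, it is $\pm\kappa\tau^{-\beta}$. Thus $w(\cdot,s)$ approaches $\{\pm\kappa\}$ locally uniformly, and uniformly in $v$. By continuity the sign is fixed for large $s$. Lemma \ref{lyap} gives the integral part of \eqref{decay}.

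In particular, blow-up points with $\varrho>0$ are ODE points. Conversely, at an ODE point or a point outside $\Sg$, the tangent pairs are flat, so $\varrho>0$ by Proposition \ref{odereg}.
\end{proof}

We denote by $\cO$ the class of the solutions $v$ in this corollary, with the sign for which \eqref{decay} holds.

\section{The frequency at ODE points}\label{sFreq}

For $\vp$ as in \eqref{phieq}, let $H=\|\vp\|^2$. Where $H>0$, put
\[
N=\frac{\|\na\vp\|^2}H,\qquad G=\frac{\|L\vp+N\vp\|^2}H,\qquad\cE=\frac{\|q(\vp)+g\|}{\sqrt H}.
\]
Since $L\vp+N\vp$ is orthogonal to $\vp$, we have $N'=-2G-2H^{-1}\int(L\vp+N\vp)(q(\vp)+g)\ud\gamma$. As in \cite{Poo96}, it follows that
\begin{equation}\label{poon}
|(\log H)'-2(1-N)|\le2\cE,\qquad N'\le-G+\cE^2 .
\end{equation}
By \eqref{phieq} and \eqref{hyper},
\begin{equation}\label{err}
\cE\le C+\frac{C\omega}{\sqrt H},\qquad\cE(s)\le C\frac{H(s-2)+\omega(s)}{\sqrt{H(s)}} .
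\end{equation}

\begin{defn}[Degeneracy]
A solution satisfying \eqref{G} in $Q_1(0,0)$ is degenerate if $H(s)=O(e^{-Ms})$ for every $M$. Let $z$ be a blow-up point of $u$, or of a limit pair, with positive ODE scale. We call $z$ degenerate if a rescaling about $z$ is degenerate, up to sign.
\end{defn}

The choice of rescaling does not matter: it only shifts $s$ and changes the cut-off.

\begin{lem}\label{ucp}
There is $c=c(n,p)>0$ such that every degenerate $v$ satisfies $|\tau^\beta v-\kappa|\le e^{-c/\tau}$ on $B_c$ for all sufficiently small $\tau$. Consequently, for $u$ or for a limit pair, the degenerate points form an open and closed subset of $\{\varrho>0\}$.
\end{lem}

\begin{proof}
Let $c_1=c_0/4$. We claim that $H(s)\le\exp(-c_1e^s)$ for large $s$. Otherwise $H\exp(2c_1e^s)$ is unbounded. At the first time $s_1$ when it reaches a large value,
\[
\log H(s_1)\ge-2c_1e^{s_1},\qquad(\log H)'(s_1)\ge-2c_1e^{s_1},
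\]
and $s_1$ can be taken as large as we like. While $H>\omega$, \eqref{poon} and \eqref{err} give $N'\le C$ and $|(\log H)'+2N|\le C$. So for $s\ge s_1$, as long as $H>\omega$,
\[
\log H(s)\ge-2c_1e^{s_1}(1+s-s_1)-C(1+s-s_1)^2\ge-3c_1e^s .
\]
Thus $H>\omega$ for all $s\ge s_1$. For large $s$, and with constants depending on $v$, we obtain
\[
N\le Cs,\qquad H\ge e^{-Cs^2},\qquad H(s-2)\le e^{Cs}H(s).
\]
By the second bound in \eqref{err} and degeneracy, $\cE$ decays exponentially. Then \eqref{poon} shows that $N$ is bounded and $H\ge e^{-Cs}$. This contradiction proves the claim.

Since $\vp$ is uniformly bounded and Lipschitz in $y$,
\[
|\vp(y,s)|^{n+2}\le C\int_{B_1(y)}\vp^2\le Ce^{(|y|+1)^2/4}H(s).
\]
For $|y|\le ce^{s/2}$ this gives the pointwise bound. Hence if $z$ is degenerate and $r\le\varrho(z)$, every point of $B_{cr}(z)$ is a degenerate blow-up point. The last assertion follows from the continuity of $\varrho$.
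\end{proof}

We call a family $\cK\subset\cO$ \emph{nondegenerate} if no sequence in $\cK$ converges, locally uniformly in $Q_1(0,0)$, to a degenerate solution.

\begin{lem}\label{freqbound}
If $\cK$ is nondegenerate, there are $s_1$ and $N_0$ such that $H>0$ and $\frac12\le N\le N_0$ for all $v\in\cK$ and $s\ge s_1$. Moreover, $\cE(s)+\int_s^\infty\cE^2\to0$ as $s\to\infty$, uniformly on $\cK$.
\end{lem}

\begin{proof}
We first prove that, for $s\ge s_1$ and with uniform constants,
\begin{equation}\label{boot}
H>0,\qquad N\le N_0,\qquad\cE^2\le C(H+e^{-s}).
\end{equation}
Solutions satisfying \eqref{G} form a compact class. So it suffices to prove \eqref{boot} along a tail of any convergent sequence $v_j\to v$ from $\cK$.

As $v$ is not degenerate, $e^{Ms}H(s)$ is unbounded for some $M\ge1$. Let $s_1$ be the first time it reaches a large value. Then
\[
H(s_1)\ge e^{-Ms_1},\qquad H\le e^{2M}H(s_1)\ \text{ on }[s_1-2,s_1],\qquad(\log H)'(s_1)\ge-M .
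\]
If $s_1$ is large, \eqref{err} and \eqref{decay} give $\cE(s_1)\le\frac12$, and \eqref{poon} gives $N(s_1)\le M+2$. For large $j$, the function $H_j$ obeys the first two displayed bounds up to a factor $2$, and $N_j(s_1)\le M+3$, $\cE_j(s_1)<1$.

Put $N_0=M+4$. As long as $N_j\le N_0$ and $\cE_j\le1$ on $[s_1,s]$, we have $(\log H_j)'\ge-2N_0$ there. Hence $H_j(s)\ge\frac12e^{-2N_0s}$ and $H_j(s-2)\le C(M)H_j(s)$. Now \eqref{err} gives $\cE_j^2\le C(M)(H_j+e^{-s})$, with $C(M)$ independent of $s_1$. If $s_1$ was chosen large, \eqref{decay} shows that $\cE_j\le\frac12$ and $\int_{s_1}^s\cE_j^2\le\frac12$. By \eqref{poon}, both bounds therefore persist for all $s$. This proves \eqref{boot}, and the last assertion follows from \eqref{decay}.

Increase $s_1$ so that $\cE\le\frac18$ for $s\ge s_1$ and $\int_{s_1}^\infty\cE^2\le\frac18$. If $N(s)<\frac12$ for some $s\ge s_1$, then $N<\frac58$ and $(\log H)'>0$ at all later times. This contradicts $H\to0$.
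\end{proof}

\section{Main covering lemma}\label{sCover}

Let $0<r_*\le1$. We consider two settings.

\emph{Setting I.} Assume that $m\le n$. Let $k=n-m$, $S=\{x\in K:\varrho(x)<r_*/2\}$, and $\Theta(x,r)=\Theta((x,0),r)$.

\emph{Setting II.} Let $k=n-1$, and let $\cK$ be a nondegenerate family. Let $v$ be a solution, and let $S$ be a Borel set such that $v_{x,1}\in\cK$ for all $x\in S$. Write $\vp_x,H_x,N_x,G_x,\cE_x$ for the quantities attached to $v_{x,1}$. For $s_r\ge s_1$, put
\[
\Theta(x,r)=N_x(s_r)+\int_{s_r}^\infty\cE_x^2 .
\]
This function is bounded, and \eqref{poon} gives
\begin{equation}\label{drop2}
\Theta(x,R)-\Theta(x,r)\ge\int_{s_R}^{s_r}G_x\ud s\qquad\text{for }r\le R .
\end{equation}

\begin{prop}\label{packing}
In either setting, if $r_*\le R\le1$, then every $r_*$-separated subset of $S\cap B_R(x)$ has at most $C(R/r_*)^k$ points. The constant depends only on $u$ and $K$ in Setting I, and only on $\cK$ in Setting II. The set $\Sg_*\cap K$ in Setting I, and the set $S$ in Setting II, are $k$-rectifiable.
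\end{prop}

We deduce this from the next lemma, which abstracts the covering arguments of \cite{NV17,EE19,FWWZ26}. Points $y_0,\dots,y_k$ are \emph{$a$-independent} if each $y_i$ with $i\ge1$ has distance at least $a$ from the affine span of the preceding ones.

\begin{lem}[Main covering]\label{cover}
Let $0\le k\le n-1$, $A\ge2$, $r_1\in(0,1]$ and $S\subset\R^n$. Let $\Theta:S\times(0,r_1]\to[0,\Lambda]$ be nondecreasing in $r$, and put $\cW(y,r)=\Theta(y,r)-\Theta(y,r/A)$. Assume the following.
\begin{enumerate}[label=$(\mathrm H\arabic*)$]
\item\label{H1} For every ball $B_r(x)$ with $r_*\le r\le r_1$, there is a $k$-dimensional subspace $V$ such that
\[
\dist^2(y-y',V)\le Ar^2\big(\cW(y,r)+\cW(y',r)\big)\qquad\text{for }y,y'\in S\cap B_r(x).
\]
\item\label{H2} For every $\alpha\in(0,1)$ there is $\delta=\delta(\alpha)\in(0,\alpha)$ with the following property. Suppose that $r_*/\delta\le r\le\delta r_1$, that $y_0,\dots,y_k\in S\cap B_r(x)$ are $\alpha r$-independent, and that
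\[
E-\delta\le\Theta(y_i,\delta r)\le\Theta(y_i,r)\le E\qquad\text{for all }i .
\]
Then $\Theta(y,\alpha r)\ge E-\alpha$ for every $y\in S\cap B_r(x)$.
\end{enumerate}
Then for $r_*\le R\le1$, every $r_*$-separated subset of $S\cap B_R(x)$ has at most $C(R/r_*)^k$ points, with $C=C(n,A,\Lambda,r_1,\delta(\cdot))$. If $S$ and $\Theta$ are Borel and the hypotheses hold for every $r_*>0$ with the same data, then $S$ is $k$-rectifiable.
\end{lem}

The proof is given in Section \ref{sProofCover}.

\begin{proof}[Proof of Proposition \ref{packing} assuming Lemma \ref{cover}]
Lemmas \ref{H1I} and \ref{H1II} verify \ref{H1}, and Lemmas \ref{H2I} and \ref{H2II} verify \ref{H2}, with data independent of $r_*$. In Setting I, $\Sg_*\cap K\subset S$ for every $r_*$.
\end{proof}

\section{Reifenberg-type theorems}\label{sReif}

For a finite measure $\nu$ on $\R^n$, let
\[
D_\nu^k(x,r)=\inf_\Pi r^{-k-2}\int_{B_r(x)}\dist^2(y,\Pi)\ud\nu(y),
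\]
where $\Pi$ ranges over the affine $k$-planes.

\begin{thm}[\cite{NV17}, Theorem 3.4]\label{reif1}
There are $\delta_{\rm R},C_{\rm R}>0$, depending only on $n$, with the following property. Let the balls $B_{a_y}(y)$, $y\in\mathcal D$, be disjoint, with $y\in B_r(x_0)$ and $a_y\le r$. Let $\nu=\sum a_y^k\delta_y$. If
\[
\int_{B_t(x)}\int_0^tD_\nu^k(y,s)\frac{\mathrm ds}s\ud\nu(y)<\delta_{\rm R}t^k\qquad\text{whenever }B_t(x)\subset B_{2r}(x_0),
\]
then $\nu(B_r(x_0))\le C_{\rm R}r^k$.
\end{thm}

\begin{thm}[\cite{AT15}]\label{reif2}
Let $k\ge1$, and let $S$ be a Borel set with $\HH^k(S)<\infty$. If $\int_0^1D^k_{\HH^k\llcorner S}(x,s)\frac{\mathrm ds}s<\infty$ for $\HH^k$-a.e.\ $x\in S$, then $S$ is $k$-rectifiable.
\end{thm}

\section{\texorpdfstring{$L^2$}{L2}-best approximation estimates}\label{sL2}

Both estimates below use the mechanism of \cite{FWWZ26}: the self-similarity defects at two points of the same time slice differ by a spatial derivative. Note that \ref{H1} remains true when $A$ is increased.

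\subsection{The estimate for the energy}

\begin{lem}\label{H1I}
Hypothesis \ref{H1} holds in Setting I.
\end{lem}

\begin{proof}
Let $A$ be large and let $r_*\le r\le A^{-2}$. Consider a ball $B_r(x)$ that meets $S$, and define the quadratic form
\[
Q(\xi)=\int_{-1}^{-A^{-2}}\!\!\int_{B_A}|\pa_\xi u_{x,r}|^2 .
\]
Since $\cZ_{y'}u-\cZ_yu=(y-y')\cdot\na u$, inequality \eqref{drop} gives
\[
Q\Big(\frac{y-y'}r\Big)\le C(A)\big(\cW(y,r)+\cW(y',r)\big)\qquad\text{for }y,y'\in S\cap B_r(x).
\]
We claim that if $A$ is large and $\cW(y,r)\le1/A$ for some $y\in S\cap B_r(x)$, then at most $k$ eigenvalues of $Q$ are smaller than $1/A$.

Otherwise, take counterexamples with $A_j\to\infty$. The rescalings $u_{y_j,r_j}$ satisfy the assumptions of Lemma \ref{sym}(1) on $(-1,0)$, with $\dim V=k+1>n-d$. Their limit is flat on $(-1,0)$ by Lemma \ref{sym}(3). Proposition \ref{odereg} gives $\varrho(y_j)\ge r_j/2$, contrary to $y_j\in S$.

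If such a $y$ exists, let $V$ be spanned by the $k$ lowest eigenvectors of $Q$. If not, then $\cW>1/A$ on $S\cap B_r(x)$, and any $V$ will do. In both cases \ref{H1} holds after increasing $A$.
\end{proof}

\subsection{The estimate for the frequency}
Integration by parts gives the weighted Hardy inequality
\begin{equation}\label{hardy}
\int|y|^2\vp^2\ud\gamma\le(4n+16N)H .
\end{equation}

\begin{lem}\label{H1II}
Hypothesis \ref{H1} holds in Setting II.
\end{lem}

\begin{proof}
Let $r$ be small and let $s\in[s_r,s_r+1]$. Put $f=w_{(x_0,0)}(\cdot,s)-\kappa$, where $B_r(x_0)$ meets $S$. For $x\in S\cap B_r(x_0)$ let $\xi_x=e^{s/2}(x-x_0)\in B_2$. Then $\vp_x(y,s)=f(y+\xi_x)$ for $|y|\le\frac1{2r}$. By \eqref{hardy}, there is $R=R(n,N_0)$ such that
\begin{equation}\label{compar}
cH_x(s)\le\int_{B_R}f^2\ud y\le CH_x(s)\qquad\text{for all such }x .
\end{equation}
Consequently
\[
\int_{B_R}\big|\Delta f-\tfrac12(y-\xi_x)\cdot\na f+N_xf\big|^2\le CG_x\int_{B_R}f^2 .
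\]
Consider the quadratic form
\[
Q_s(\xi)=\Big(\int_{B_R}f^2\Big)^{-1}\min_{\lambda\in\R}\int_{B_R}|\pa_\xi f-\lambda f|^2 .
\]
Subtracting the expressions for two centers gives $Q_s(\xi_x-\xi_{x'})\le C(G_x+G_{x'})$. By \eqref{drop2}, the form $Q=\int_{s_r}^{s_r+1}Q_s\ud s$ satisfies
\[
Q\Big(\frac{x-x'}r\Big)\le C\big(\cW(x,r)+\cW(x',r)\big).
\]

There is $c>0$ such that $\operatorname{tr}Q_s\ge c$ whenever $G_x(s)\le c$ for some $x$. Indeed, along a sequence with $G_x\to0$, the Hermite expansion shows that $\vp_x/\sqrt{H_x}$ subconverges in $H^1(\gamma)$ to an eigenfunction of $-L$ with eigenvalue in $[\frac12,N_0]$. This is a nonconstant polynomial. If also $\operatorname{tr}Q_s\to0$, each of its partial derivatives would be a multiple of it, which is impossible.

Hence, if $\cW(x,r)\le c/2$ for some $x\in S\cap B_r(x_0)$, then $\operatorname{tr}Q\ge c/2$. In that case take for $V$ the orthogonal complement of a top eigenvector of $Q$. Otherwise any hyperplane will do.
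\end{proof}

\subsection{A packing lemma}
Assume \ref{H1}, and let $\nu$ be a finite measure on $S$. Choose $y'$ at which $\cW(\cdot,r)$ is at most its $\nu$-average over $B_r(x)$. Comparison with the plane $y'+V$ gives the $L^2$-best approximation estimate
\begin{equation}\label{L2}
D_\nu^k(x,r)\le2Ar^{-k}\int_{B_r(x)}\cW(y,r)\ud\nu(y)\qquad\text{for }r_*\le r\le r_1 .
\end{equation}

\begin{lem}\label{keypack}
Assume \ref{H1}. There is $\va=\va(n,A)>0$ with the following property. Let $R\le r_1$, and let $\mathcal D\subset S\cap B_R(x_0)$. Suppose that the balls $B_{a_y}(y)$, $y\in\mathcal D$, are disjoint, with $r_*\le a_y\le R/8$, and that $\int_{a_y}^R\cW(y,s)\frac{\mathrm ds}s\le\va$ for all $y\in\mathcal D$. Then $\sum a_y^k\le C(n)R^k$.
\end{lem}

\begin{proof}
Put $\nu_r=\sum_{a_y\le r}a_y^k\delta_y$. We prove by upward induction over $r=2^{-i}R\le R/8$ that $\nu_r(B_r(x))\le C_{\rm R}r^k$ for all $x$. The case $r=R/8$ implies the lemma, and the case $r<r_*$ is trivial.

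Assume the bound for the smaller dyadic radii. Covering and disjointness then give $\nu_s(B_{2s}(x))\le C_1(n)s^k$ for all $x$ and all $s\le2r$. Let $\nu=\nu_r\llcorner B_r(x_1)$, and let $y$ be in its support. If $s\le a_y$, then $D_\nu^k(y,s)=0$. If $s>a_y$, disjointness gives $\nu\llcorner B_s(y)\le\nu_s$. By \eqref{L2} and Fubini's theorem, for $t\le2r$,
\[
\int_{B_t(x)}\int_0^tD_\nu^k(y,s)\frac{\mathrm ds}s\ud\nu(y)\le2AC_1\int_{B_{2t}(x)}\int_{a_z}^t\cW(z,s)\frac{\mathrm ds}s\ud\nu_t(z)\le2AC_1^2\va t^k .
\]
For small $\va$, Theorem \ref{reif1} completes the induction.
\end{proof}

\section{Dichotomy property}\label{sDich}

Hypothesis \ref{H2} says that either the pinched points lie near a $(k-1)$-plane, or all points of $S$ in the ball are pinched. In both settings we argue by contradiction. Fix $\alpha$ and take counterexamples in balls $B_{r_j}(x_j)$, with $\delta_j\to0$ and $E_j\to E$. Then $r_j\to0$. After rescaling these balls to $B_1$, the independent points $z_{i,j}$ converge to points $z_0,\dots,z_k$ that span an affine $k$-plane $\Pi$. The points $y_j\in S$ with
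\begin{equation}\label{fail}
\Theta(y_j,\alpha r_j)<E_j-\alpha
\end{equation}
become points $\hat y_j\to z$.

\begin{lem}\label{H2I}
Hypothesis \ref{H2} holds in Setting I.
\end{lem}

\begin{proof}
Let $u_j=u_{x_j,r_j}\to P$. By \eqref{drop}, $\cZ_{z_{i,j}}u_j\to0$ in $L^2_{\rm loc}(\R^n\times(-1,0))$ for each $i$. Taking differences and using Lemma \ref{sym}(1), we see that $P$ is invariant along $\Pi$ on $(-1,0)$.

If $z\in\Pi$, then \eqref{sandwich} gives
\[
\liminf_j\Theta(y_j,\alpha r_j)\ge\Phi((z,0),\alpha)=\Phi((z_0,0),\alpha)=E,
\]
which contradicts \eqref{fail}.

Suppose that $z\notin\Pi$. By Helly's theorem, the functions $\lambda\mapsto\Theta(y_j,\lambda r_j)$ converge pointwise to a monotone function, which has a limit at $0$. We can therefore choose $\lambda_j\to0$ so slowly that
\begin{itemize}
\item $\lambda_j\ge\delta_j$ and $\Theta(y_j,\lambda_jr_j)-\Theta(y_j,\lambda_j^2r_j)\to0$;
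\item the rescalings $\tilde u_j=u_{y_j,\lambda_jr_j}$ satisfy $\cZ_{(z_{i,j}-\hat y_j)/\lambda_j}\tilde u_j\to0$ in $L^2_{\rm loc}(\R^n\times(-1,0))$.
\end{itemize}
The first property gives $\cZ_0\tilde u_j\to0$. Hence $\pa_\xi\tilde u_j\to0$ for all $\xi$ in the span of the vectors $z_i-z$, which has dimension $k+1>n-d$. Lemma \ref{sym} and Proposition \ref{odereg} give $\varrho(y_j)\ge\lambda_jr_j/2\ge\delta_jr_j/2$. Since $\delta_jr_j\ge r_*$ in the $j$th counterexample, this contradicts $y_j\in S$.
\end{proof}

\begin{lem}\label{H2II}
Hypothesis \ref{H2} holds in Setting II.
\end{lem}

\begin{proof}
Let $v_j$ be the rescaled solutions. Put $\psi_j=c_j\tau(\tau^\beta v_j-\kappa)$, normalized by $\int_{B_R}\psi_j(\cdot,-1)^2=1$, with $R$ as in \eqref{compar}. Consider any of the centers $z_{i,j}$ or $\hat y_j$, and measure $s$ from the scale $r_j$. By \eqref{compar}, \eqref{poon} and Lemma \ref{freqbound}, the function $c_j^2H$ is bounded above and below on bounded intervals of $s\ge0$. Also $N\le N_0$ and $\cE\to0$.

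Hence $\psi_j$ is bounded in $H^1_{\rm loc}(\R^n)$ and $(\pa_t-\Delta)\psi_j\to0$ in $L^2_{\rm loc}(\R^n)$, locally uniformly in $t\in[-1,0)$. A subsequence converges in $C_{\rm loc}([-1,0);L^2_{\rm loc})$ to a caloric function $\psi\ne0$. By \eqref{hardy}, the Gaussian norms converge as well. At each limit center,
\[
c_j^2H(s)\to H^\infty(s)=\sum_{l\ge0}a_l^2e^{(2-l)s},
\]
where $a_l$ is the norm of the homogeneous part of $\psi$ of degree $l$ about that center. By \eqref{poon}, the integrals of $N$ over bounded intervals converge to those of $N^\infty=1-\frac12(\log H^\infty)'$. Moreover $\Theta-N\to0$, by Lemma \ref{freqbound}.

At each $z_i$ we get $N^\infty\equiv E$. So $\psi$ is a caloric polynomial, homogeneous of degree $2E$ about each $(z_i,0)$. By Euler's identity, $\psi$ is invariant along the hyperplane $\Pi$, and $|\psi(\cdot,0)|=c\dist(\cdot,\Pi)^{2E}$ with $c>0$.

At $z$ we have $N^\infty\ge\frac12$ for all $s$. This forces $a_0=0$ there, that is, $\psi(z,0)=0$. Hence $z\in\Pi$, and $N^\infty\equiv E$ at $z$. By the monotonicity of $\Theta$, this contradicts \eqref{fail}.
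\end{proof}

\section{The proof of Lemma \ref{cover}}\label{sProofCover}

We may assume that $S$ is $r_*$-separated. We choose constants in the following order: $\theta=\theta(n)$ small, $\alpha=\alpha(n,A,\theta)$ small, $\delta=\delta(\alpha)$, and $M$ large. It suffices to treat $r_*\le R\le\delta r_1$. Define
\[
Z(E)=\sup_{x\in\R^n,\ r_*\le r\le\delta r_1}\Big(\frac{r_*}r\Big)^k\#\{y\in S\cap B_r(x):\Theta(y,r)\le E\}.
\]
This number is finite, and it vanishes for $E<0$. The counting estimate follows by iterating
\begin{equation}\label{Zrec}
Z(E)\le M\big(Z(E-\delta)+1\big).
\end{equation}
Suppose that \eqref{Zrec} fails, and write $Z=Z(E)>M$. Choose a ball $B_R(x_0)$ for which the set $F=\{y\in S\cap B_R(x_0):\Theta(y,R)\le E\}$ satisfies $\#F>\frac12Z(R/r_*)^k$. By the monotonicity of $\Theta$,
\begin{equation}\label{upper}
\#(F\cap B_r(x))\le Z(r/r_*)^k\qquad\text{for all }x\text{ and }r_*\le r\le R .
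\end{equation}

\emph{Step 1. Stopping radii.} Call a ball $B_r(y)$ with $r\ge r_*$ heavy if it contains at least $\theta Z(r/r_*)^k$ points of $F$. Since $F$ is $r_*$-separated and $k<n$, a heavy ball has $r\ge10r_*/\delta$ when $M$ is large. This applies in particular to $B_R(x_0)$. For $y\in F$, let $r_y$ be the largest of $R,R/2,R/4,\dots$ for which $B_{r_y}(y)$ is not heavy. Then $r_y\ge5r_*/\delta$.

\emph{Step 2. Pinching down to the stopping radius.} Suppose that $r_y<R$, and let $r=2r_y$, so that $B_r(y)$ is heavy. Covering it by balls of radius $\delta r$, we see that it contains at most $C\delta^{k-n}Z(E-\delta)(r/r_*)^k$ points $z\in F$ with $\Theta(z,\delta r)\le E-\delta$. By \eqref{upper}, it contains at most $C\alpha Z(r/r_*)^k$ points of $F$ within distance $\alpha r$ of any given plane of dimension less than $k$.

For small $\alpha$ and large $M$, the sum of these two numbers is less than $\theta Z(r/r_*)^k$. So we can choose successively $\alpha r$-independent points $y_0,\dots,y_k\in F\cap B_r(y)$ with $\Theta(y_i,\delta r)>E-\delta$. By \ref{H2}, $\Theta(y,2\alpha r_y)\ge E-\alpha$. If $\alpha\le1/(10A)$, it follows that
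\[
\int_{r_y/5}^R\cW(y,s)\frac{\mathrm ds}s\le\log A\,\big(\Theta(y,R)-\Theta(y,2\alpha r_y)\big)\le\alpha\log A .
\]

\emph{Step 3. Counting.} By Vitali's lemma there is $\mathcal D\subset F$ such that the balls $B_{r_y/5}(y)$, $y\in\mathcal D$, are disjoint and the balls $B_{r_y}(y)$ cover $F$. At most $C(n)$ of them have $r_y=R$. For small $\alpha$, Lemma \ref{keypack} applies to the others. Hence $\sum_{\mathcal D}r_y^k\le C(n)R^k$. None of these balls is heavy, so $\#F\le C(n)\theta Z(R/r_*)^k$. For small $\theta$ this is a contradiction, and \eqref{Zrec} is proved.

\emph{Step 4. Rectifiability.} Now let $S$ satisfy the hypotheses for every $r_*$. We may assume that $S$ is bounded. The counting estimate shows that $\nu=\HH^k\llcorner S$ satisfies $\nu(B_r(x))\le Cr^k$ for $r\le1$. If $k=0$, then $S$ is finite. If $k\ge1$, then \eqref{L2} and Fubini's theorem give
\[
\int\!\!\int_0^{r_1}D_\nu^k(x,s)\frac{\mathrm ds}s\ud\nu(x)\le C\int\!\!\int_0^{r_1}\cW(y,s)\frac{\mathrm ds}s\ud\nu(y)\le C\Lambda\,\nu(S)\log A .
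\]
Theorem \ref{reif2} completes the proof.\qed

\section{Proof of main theorems}\label{sMain}

We use the standard fact that a relatively closed $\HH^{n-1}$-null set does not disconnect a domain in $\R^n$.

\begin{lem}\label{local}
Consider $u$ or a limit pair, and let $K_1$ be a compact set of nondegenerate blow-up points with positive ODE scale. Then $K_1$ is $(n-1)$-rectifiable, and $\cL^n(B_r(K_1))\le Cr$ for $r\in(0,1)$. In particular, every interior point of the blow-up set with positive ODE scale is degenerate.
\end{lem}

\begin{proof}
In the case of $u$, choose $K\supset K_1$. Fix $R>0$ below the minimum of the ODE scale on $K_1$. The rescalings by $R$ about the points of $K_1$, with the appropriate signs, form a family in $\cO$. Any limit of this family is, up to sign, a rescaling about a point of $K_1$. So the family is nondegenerate. Apply Proposition \ref{packing} in Setting II, once for each sign. The last assertion follows because, by Lemma \ref{ucp}, a nondegenerate point has a neighborhood without degenerate points.
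\end{proof}

\subsection{Proof of Theorem \ref{main1}}

(1) By Corollary \ref{uniform}, $\Sg_*=\{\varrho=0\}$ is closed in $\om$. If $m>n$, then $d>n$, and all tangent pairs are flat by Lemma \ref{sym}(3). So $\Sg_*=\emptyset$ by Proposition \ref{odereg}. If $m\le n$, apply Proposition \ref{packing} in Setting I.

(2) By (1), $\om\setminus\Sg_*$ is connected and dense in $\om$. If it contains one degenerate point, then all its points are degenerate by Lemma \ref{ucp}, and $\Sg=\om$. Thus $u$ has no degenerate points when $\Sg\ne\om$. Now apply Lemma \ref{local} to the compact subsets of $\Sg\setminus\Sg_*$.

(3) Let $\om=\R^n$ and $u_0\to0$ at infinity. Then $u$ and $\na u$ tend to $0$ at infinity, uniformly on compact subintervals of $(-T,0)$. So $\Theta((x,t_0),\va_0)\le\va_0$ for large $|x|$ and all $t_0\in[-r_0^2,0]$. By Lemma \ref{epsreg}, $\Sg$ is bounded.

Now let $\om$ be bounded. The boundary is strictly convex near a point farthest from the origin. So there is a ball $B$, centered on $\pa\om$, such that $\om\cap B$ is convex. Extend $u$ by zero, take $\chi\in C_0^\infty(B,[0,1])$ equal to $1$ on $\frac12B$, and let $K'=\overline\om\cap\frac14B$. In \eqref{EI}, the only new term is the contribution
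\[
-\frac14\int_{\pa(e^{s/2}(\om-x))}|\na w|^2(y\cdot\mathbf n)\zeta^2\rho
\]
to $E'$, where $\mathbf n$ is the outer normal; see \cite{GK87}. It is nonpositive by convexity. Hence Proposition \ref{mono} holds with this $K'$, and Lemma \ref{epsreg} holds for cylinders inside $\om$.

The function $x\mapsto\Theta((x,0),0+)$ is upper semicontinuous on $\pa\om\cap\frac14B$, so it has a point of continuity $x_0$. Then $\Theta((x,0),r)\to\Theta((x_0,0),0+)$ as $r\to0$ and $x\to x_0$ along $\pa\om$. Rotate so that $e_n$ is the inner normal at $x_0$, and let $u_j=u_{x_0,r_j}\to(v,\mu)$ with $r_j\to0$. By \eqref{drop}, $\cZ_zu_j\to0$ in $L^2_{\rm loc}$ for every $z\in\{x_n=0\}$.

The proofs of Lemmas \ref{pairs}(1)--(3) and \ref{sym} apply in the open half-space. They show that $v=\tau^{-\beta}W(x_n/\sqrt\tau)$. Since $n-1>n-d$, they also show that there is no concentration in $\{x_n>0,\ t<0\}$. We have $W\in H^1_{\rm loc}(\R)$ and $W=0$ on $(-\infty,0)$, so $W(0)=0$. The odd extension of $W|_{[0,\infty)}$ is thus a stationary solution of \eqref{weq} on $\R$, and it vanishes by \eqref{poho}.

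So $v=0$, and $\mu$ is carried by $\{x_n=0\}$. By \eqref{uloc}, $\Phi((Re_n,0),1)<\va_0$ for large $R$. Hence $x_0+r_jRe_n\in\om\setminus\Sg$ for large $j$.\qed

\subsection{Limit pairs that blow up everywhere}
Call a limit pair $P$ \emph{total} if $\Sg(P)=\R^n$. By Lemma \ref{pairs}(2), tangent pairs and blow-downs of total pairs are total.

\begin{prop}\label{total}
Assume \eqref{NB}. Then every total self-similar limit pair is flat. Moreover, if a sequence of rescalings $u_{x_j,r_j}$ converges to a total pair, then $\varrho(x_j)/r_j\to\infty$.
\end{prop}

\begin{proof}
Suppose that some total self-similar pair is not flat. Among all such pairs, choose $P=(W,\mu_0\otimes\mathrm ds)$ invariant under a subspace $V$ of the largest possible dimension. By Lemma \ref{sym}(3), $\ell=\dim V^\perp\ge d>2$.

\emph{Step 1. The profile at infinity.} For $z\notin V$, the tangent pairs of $P$ at $z$ are flat, by Corollary \ref{tangent} and maximality. So $\varrho_P(z)>0$ by Proposition \ref{odereg}, and $z$ is degenerate by Lemma \ref{local}. Apply Lemma \ref{ucp} at finitely many points of the unit sphere of $V^\perp$, which is connected. After a change of sign, $f=W-\kappa$ is a classical solution of
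\[
\Delta f-\tfrac12y\cdot\na f+bf=0\qquad\text{in }V^\perp\setminus B_{R_0},
\]
for some $R_0$, with $b$ bounded and $|f|\le e^{-c|y|^2}$. By elliptic estimates, $\na f$ has Gaussian decay too.

\emph{Step 2. The profile is constant.} We use Kato's method \cite{Kat59}. In polar coordinates on $V^\perp$, let $F=r^Mf$. Then
\[
F_{rr}+\Big(\frac{\ell-1-2M}r-\frac r2\Big)F_r+\frac{\Delta_{\mathbb S}F}{r^2}+\Big(\frac{M(M+2-\ell)}{r^2}+\frac M2+b\Big)F=0 .
\]
Put
\[
\mathcal J(r)=\int_{\mathbb S^{\ell-1}}\Big(r^2F_r^2-|\na_{\mathbb S}F|^2+\Big(M(M+2-\ell)+\frac{Mr^2}2\Big)F^2\Big).
\]
For $M\ge\max\{\ell,\sup b^2\}$,
\[
\mathcal J'(r)=\int_{\mathbb S^{\ell-1}}\Big(\big(r^3+2(2M+2-\ell)r\big)F_r^2-2r^2bFF_r+MrF^2\Big)\ge0 .
\]
Since $\mathcal J(\infty)=0$, we have $\mathcal J\le0$. But if $f\not\equiv0$ on a sphere of radius $r>R_0$, then $\mathcal J(r)>0$ for large $M$. Hence $f=0$ outside $B_{R_0}$.

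By Lemma \ref{sym}(2), $\R^n\setminus S_0$ is connected. On this set $f$ solves a linear equation with principal part $\Delta$ and locally bounded coefficients. Weak unique continuation gives $W=\kappa$ almost everywhere.

\emph{Step 3. There is no concentration.} As $P$ is not flat, $S_0\ne\emptyset$. Thus the blow-up is not of type I, and by \eqref{NB} the number $n-d$ is positive and not an integer. The measure $\nu=\rho\,(\mu_0-\kappa^{p+1}\mathrm dy)$ is carried by $S_0$. By Lemma \ref{sym}(2), its lower $(n-d)$-density is positive on $S_0$.

Let $w_j$ be rescalings converging to $P$, in similarity variables. For $\Xi\in C_0^\infty(\R^n,\R^n)$, testing \eqref{weq} with $\Xi\cdot\na w_j$ gives
\[
\int\Big(e(w_j)\big(\dv\Xi-\tfrac12y\cdot\Xi\big)-\na\Xi:(\na w_j\otimes\na w_j)\Big)\ud\gamma=\int\pa_sw_j\,\Xi\cdot\na w_j\ud\gamma .
\]
Average in $s$ against $\eta$ and let $j\to\infty$. The right side tends to $0$ by Corollary \ref{tangent}. By \eqref{wsq}, $\rho\na w_j\otimes\na w_j$ subconverges to a nonnegative matrix-valued measure $\mathbb A$ with trace $\nu$. Also, $\rho e(w_j)$ converges to $\nu/d$ plus a constant multiple of $\gamma$, and the latter contributes nothing. Thus
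\[
\int\big(\dv\Xi-\tfrac12y\cdot\Xi\big)\ud\nu=d\int\na\Xi:\mathrm d\mathbb A .
\]
Take $\Xi=\sigma(|y-y_0|/r)(y-y_0)$, where $r\le1$ and $\sigma$ is a nonincreasing cut-off vanishing on $[1,\infty)$. Then $\na\Xi\le\sigma\,\mathrm{Id}$. So $a(r)=\int\sigma(|y-y_0|/r)\ud\nu$ satisfies
\[
ra'(r)\ge\big(n-d-C(y_0)r\big)a(r).
\]
Letting $\sigma$ increase to the indicator function of $[0,1)$, we find that $e^{Cr}r^{d-n}\nu(B_r(y_0))$ is nondecreasing. Hence $\nu\ne0$ has a positive and finite $(n-d)$-density at $\nu$-almost every point. Marstrand's theorem \cite[Theorem 14.10]{Mat95} states that this is possible only if $n-d$ is an integer. This contradiction proves the first assertion.

For the second, suppose that $\varrho(x_j)\le Cr_j$ along a subsequence. A blow-down of the limit pair is total and self-similar, hence flat. So, along a further subsequence, there are $\lambda_j\to\infty$ with $\lambda_jr_j\to0$ such that $u_{x_j,\lambda_jr_j}$ converges to a flat pair. Proposition \ref{odereg} gives $\varrho(x_j)\ge\lambda_jr_j/2$, a contradiction.
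\end{proof}

\subsection{Proof of Theorem \ref{main2}}\

\emph{Step 1. We have $\Sg\ne\om$.} By Theorem \ref{main1}(3), we only need to exclude $\Sg=\om=\R^n$. In that case take $K=\R^n$. Every limit pair is total, so Proposition \ref{total} gives $\inf\varrho>0$. Hence $w=w_{(0,0)}$ is bounded.

By Lemma \ref{local}, the origin is degenerate. After a change of sign, Lemma \ref{ucp} gives $\|w(s)-\kappa\|\le\exp(-ce^s)$ for large $s$. The function $w-\kappa$ satisfies the equation in \eqref{phieq} with $g=0$, so \eqref{poon} holds for it with $\cE\le C$. If it were nonzero at some time, then $N\le Cs$ and $H\ge e^{-Cs^2}$ for large $s$, which is impossible. Thus $u=\kappa\tau^{-\beta}$, and $u_0$ is constant, contrary to the assumption.

So Theorem \ref{main1}(2) applies. The set $\Sg$ is rectifiable, and $u$ has no degenerate points. If $m>n$, we are done. Assume that $m\le n$, and let $K$ be compact.

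\emph{Step 2. A uniform frequency bound.} We claim that the family
\[
\cK=\cO\cap\{\pm u_{x,R}:x\in\Sg\cap K,\ 0<R\le\varrho(x)\le2R\}
\]
is nondegenerate. Suppose that $\pm u_{x_j,R_j}\in\cK$ converges to a degenerate solution. If $R_j\not\to0$, then $u$ has a degenerate point, which is impossible. So $R_j\to0$, and the rescalings converge to a limit pair $P$ with a degenerate point at $0$.

If $\varrho_P(z)=0$, upper semicontinuity gives $\varrho(x_j+R_jz)/R_j\to0$. Apply Proposition \ref{packing} in Setting I to a compact neighborhood of $K$. It shows that, for $r\le1$, every $r$-separated subset of $\{\varrho_P=0\}$ in a unit ball has at most $Cr^{m-n}$ points. Hence $\{\varrho_P>0\}$ is connected and dense. By Lemma \ref{ucp}, $P$ is total. Proposition \ref{total} then gives $\varrho(x_j)/R_j\to\infty$, contrary to the definition of $\cK$.

\emph{Step 3. Summation over the ODE scale.} Let $r\in(0,1)$, and let $F\subset\Sg\cap K$ be a maximal $r$-separated set. By Setting I, at most $Cr^{m-n}$ points of $F$ have $\varrho<r$.

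Let $R=2^ir$ with $i\ge0$ and $R\le\max_K\varrho$. By Setting I again, the set $\Sg\cap K\cap\{R\le\varrho<2R\}$ is covered by $CR^{m-n}$ balls of radius $R$. Rescale each ball to unit size, and apply Proposition \ref{packing} in Setting II with the family $\cK$, once for each sign. Each ball contains at most $C(R/r)^{n-1}$ points of $F$ from this set. Therefore
\[
\#F\le Cr^{m-n}+Cr^{1-n}\sum_RR^{m-1}\le Cr^{1-n}.
\]
This proves \eqref{mink}.\qed

\begin{thebibliography}{99}

\bibitem{AT15}
J.~Azzam and X.~Tolsa. Characterization of $n$-rectifiability in terms of Jones' square function: Part II. {\em Geom. Funct. Anal.}, 25:1371--1412, 2015.

\bibitem{BQ89}
C.~J. Budd and Y.-W. Qi. The existence of bounded solutions of a semilinear elliptic equation. {\em J. Differential Equations}, 82:207--218, 1989.

\bibitem{CDZ07}
K.-S. Chou, S.-Z. Du, and G.-F. Zheng. On partial regularity of the borderline solution of semilinear parabolic problems. {\em Calc. Var. Partial Differential Equations}, 30:251--275, 2007.

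\bibitem{DMSV18}
C.~De Lellis, A.~Marchese, E.~Spadaro, and D.~Valtorta. Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps. {\em Comment. Math. Helv.}, 93:737--779, 2018.

\bibitem{DMWZ26}
M.~del Pino, M.~Musso, J.~Wei, and Y.~Zhou. Collapsing-tube type II blow-up for the energy-supercritical heat equation. Preprint, arXiv:2607.16733, 2026.

\bibitem{EE19}
N.~Edelen and M.~Engelstein. Quantitative stratification for some free-boundary problems. {\em Trans. Amer. Math. Soc.}, 371:2043--2072, 2019.

\bibitem{FK92}
S.~Filippas and R.~V. Kohn. Refined asymptotics for the blowup of $u_t-\Delta u=u^p$. {\em Comm. Pure Appl. Math.}, 45:821--869, 1992.

\bibitem{FWWZ26}
H.~Fu, W.~Wang, K.~Wu, and Z.~Zhang. Stratification and rectifiability of harmonic map flows via tangent measures. {\em Math. Ann.}, 395, 2026.

\bibitem{GK85}
Y.~Giga and R.~V. Kohn. Asymptotically self-similar blow-up of semilinear heat equations. {\em Comm. Pure Appl. Math.}, 38:297--319, 1985.

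\bibitem{GK87}
Y.~Giga and R.~V. Kohn. Characterizing blowup using similarity variables. {\em Indiana Univ. Math. J.}, 36:1--40, 1987.

\bibitem{GK89}
Y.~Giga and R.~V. Kohn. Nondegeneracy of blowup for semilinear heat equations. {\em Comm. Pure Appl. Math.}, 42:845--884, 1989.

\bibitem{GMS04}
Y.~Giga, S.~Matsui, and S.~Sasayama. Blow up rate for semilinear heat equations with subcritical nonlinearity. {\em Indiana Univ. Math. J.}, 53:483--514, 2004.

\bibitem{Har20}
J.~Harada. A type II blowup for the six dimensional energy critical heat equation. {\em Ann. PDE}, 6, 2020.

\bibitem{HV94}
M.~A. Herrero and J.~J.~L. Vel\'azquez. Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques. {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 319:141--145, 1994.

\bibitem{Kat59}
T.~Kato. Growth properties of solutions of the reduced wave equation with a variable coefficient. {\em Comm. Pure Appl. Math.}, 12:403--425, 1959.

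\bibitem{Lep88}
L.~A. Lepin. Countable spectrum of eigenfunctions of a nonlinear heat-conduction equation with distributed parameters. {\em Differential Equations}, 24:799--805, 1988.

\bibitem{Mat95}
P.~Mattila. {\em Geometry of sets and measures in Euclidean spaces}. Cambridge University Press, 1995.

\bibitem{MZ98}
F.~Merle and H.~Zaag. Optimal estimates for blowup rate and behavior for nonlinear heat equations. {\em Comm. Pure Appl. Math.}, 51:139--196, 1998.

\bibitem{MZ00}
F.~Merle and H.~Zaag. A Liouville theorem for vector-valued nonlinear heat equations and applications. {\em Math. Ann.}, 316:103--137, 2000.

\bibitem{NV17}
A.~Naber and D.~Valtorta. Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps. {\em Ann. of Math. (2)}, 185:131--227, 2017.

\bibitem{Nel73}
E.~Nelson. The free Markoff field. {\em J. Funct. Anal.}, 12:211--227, 1973.

\bibitem{Poo96}
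C.-C. Poon. Unique continuation for parabolic equations. {\em Comm. Partial Differential Equations}, 21:521--539, 1996.

\bibitem{Sch12}
R.~Schweyer. Type II blow-up for the four dimensional energy critical semi linear heat equation. {\em J. Funct. Anal.}, 263:3922--3983, 2012.

\bibitem{Vel93}
J.~J.~L. Vel\'azquez. Estimates on the $(n-1)$-dimensional Hausdorff measure of the blow-up set for a semilinear heat equation. {\em Indiana Univ. Math. J.}, 42:445--476, 1993.

\bibitem{WW15}
K.~Wang and J.~Wei. Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems. {\em Int. Math. Res. Not. IMRN}, 2015.

\bibitem{WW21}
K.~Wang and J.~Wei. Refined blowup analysis and nonexistence of type II blowups for an energy critical nonlinear heat equation. Preprint, arXiv:2101.07186, 2021.

\bibitem{WWW25}
K.~Wang, J.~Wei, and K.~Wu. $F$-stability, entropy and energy gap for supercritical Fujita equation. {\em J. Reine Angew. Math.}, 2025.

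\bibitem{Zaa02}
H.~Zaag. On the regularity of the blow-up set for semilinear heat equations. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 19:505--542, 2002.

\end{thebibliography}

\end{document}
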